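\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=25mm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\mmu}{\boldsymbol{\mu}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\br}{\operatorname{br}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\noindent{\large\bfseries Monotone Hurwitz numbers and the vanishing homology of Hurwitz spaces}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

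\noindent\emph{Abstract.} Monotone Hurwitz numbers count factorisations in the symmetric group subject to an ordering condition with no evident meaning for branched covers. We prove that they are Milnor numbers. The homology of a Hurwitz space relative to a level set of the sum of the squares of the critical values is free, lies in the middle degree, and has rank equal to a monotone Hurwitz number. For covers of large degree, the level set is homotopy equivalent to the wedge of a moduli space of curves with that many spheres. This comes from a theorem on Hurwitz spaces over any affine curve, which also gives Andreotti--Frankel vanishing and generic vanishing. We deduce nearly square-root cancellation in sums of Dirichlet characters of large order over the discriminants of degree $d$ extensions of $\F_q(t)$, for every $d$ and for large $q$ prime to $d!$.

\tableofcontents

\section{Introduction}\label{sec:intro}

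The monotone Hurwitz number $\vec H_{g,n}(\mmu)$ counts transitive factorisations of a permutation of cycle type $\mmu=(\mu_1,\ldots,\mu_n)$ into $m=2g-2+n+|\mmu|$ transpositions whose larger entries weakly increase. Goulden, Guay-Paquet and Novak introduced these numbers to describe the HCIZ integral~\cite{GGN}. Do, Dyer and Mathews proved that they obey the topological recursion on the curve $xy^2+y+1=0$, and asked for their algebro-geometric meaning~\cite{DDM}. An ELSV-type formula in terms of $\kappa$ and $\psi$ classes was found soon afterwards~\cite{ALS,DK}. It does not explain what monotonicity has to do with covers. A simple Hurwitz number is the degree of a branch morphism, whereas monotonicity refers to an ordering of the sheets, which a cover does not have.

In this paper, we identify monotone Hurwitz numbers with ranks of homology groups. Let $\cH_{g,\mmu}$ be the space of meromorphic functions $f$ on smooth connected curves of genus $g$, with labelled poles of orders $\mu_1,\ldots,\mu_n$. Each pole carries a tangent vector with respect to which the leading coefficient of $f$ is $1$. The finite critical points may be degenerate. This is a smooth variety of dimension $m$. If $z_1,\ldots,z_m$ are the finite critical values, listed with multiplicity, put
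\[
W(f)=z_1^2+z_2^2+\cdots+z_m^2\qquad\text{and}\qquad F_{g,\mmu}=W^{-1}(1).
\]
The function $W$ is homogeneous under rescaling of $f$, and $F_{g,\mmu}$ is its Milnor fibre. Write $\vec{\mathcal M}_{g,n}$ for the moduli space of smooth curves with $n$ labelled points and a non-zero tangent vector at each.

\begin{theorem}\label{thm:milnor}
The group $H_i(\cH_{g,\mmu},F_{g,\mmu};\Z)$ vanishes for $i\neq m$. For $i=m$, it is free of rank $\mu_1\cdots\mu_n\,\vec H_{g,n}(\mmu)$. If $|\mmu|\geq 2g+n$ and $m\geq3$, there is a homotopy equivalence
\[
F_{g,\mmu}\simeq\vec{\mathcal M}_{g,n}\vee\bigvee S^{m-1},
\]
in which the number of spheres is $\mu_1\cdots\mu_n\,\vec H_{g,n}(\mmu)$.
\end{theorem}

For $(g,n)\neq(0,2)$, this rank is exactly the coefficient of $\prod x_i^{\mu_i-1}\,\mathrm dx_i$ in the correlation differential $\omega_{g,n}$ of~\cite{DDM}. So the topological recursion computes Milnor numbers in every genus.

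Theorem~\ref{thm:milnor} comes from a result for an arbitrary smooth connected affine target curve $X$. Let $\cH$ be a Hurwitz space of smooth connected degree $d$ covers with $m\geq1$ branch points in $X$ and prescribed ramification over the punctures. Let $M_k$ be the corresponding count of factorisations with $k$ monotone blocks. Both are defined in Section~\ref{sec:hurwitz}. A rank one local system $\Lambda$ on $X$ induces a local system $\Lambda^{(m)}$ on $\cH$, with fibre $\Lambda_{z_1}\otimes\cdots\otimes\Lambda_{z_m}$.

\begin{theorem}\label{thm:general}
The Hurwitz space $\cH$ has the following properties.
\begin{enumerate}
\item[(a)] For every local system $L$ on $\cH$, we have $H_i(\cH;L)=0$ for $i>m$.
\item[(b)] Let $\varphi$ be a non-constant regular function on $X$ of degree $\delta$, and let $F$ be a general fibre of $W=\sum\varphi(z_i)$. Then the pair $(\cH,F)$ is $(m-1)$-connected. For every local system $L$, we have $H_i(\cH,F;L)=0$ for $i\neq m$. The group $H_m(\cH,F;L)$ has a filtration with $M_{\delta-\chi(X)}$ quotients, each a stalk of $L$.
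\item[(c)] Suppose that $X$ has at least two punctures. Let $\Lambda$ be a rank one complex local system on $X$ with monodromy $\zeta$ about one of them, and let $N\leq\infty$ be the order of $\zeta^{d!}$. Then $H^i_c(\cH;\Lambda^{(m)})=0$ unless $m\leq i\leq m+m/N$. If $N>m$, then $\dim H_c^m(\cH;\Lambda^{(m)})=M_{-\chi(X)}$.
\end{enumerate}
\end{theorem}

Parts (a) and (b) are what one would expect of an affine variety and a tame function on it. The classical theorems do not apply directly. Branch points can collide to produce a singular curve, so the branch morphism is not proper and only shows that $\cH$ is quasi-affine.

Part (c) has an arithmetic consequence. Let $q$ be a power of a prime $p>d\geq2$. Let $Q\in\F_q[t]$ be squarefree of degree $r\geq2$, and let $\psi$ be a Dirichlet character modulo $Q$. Define
\[
\Sigma_d(m,\psi)=\sum_{\deg D_K=m}\frac{\psi(D_K)}{\#\operatorname{Aut}K}.
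\]
The sum is over isomorphism classes of degree $d$ extensions $K$ of $\F_q(t)$ with constant field $\F_q$, and $D_K$ is the monic discriminant of the integral closure of $\F_q[t]$ in $K$. The expected number of terms is of order $q^m$.

\begin{theorem}\label{thm:sums}
Let $N$ be a positive integer. Suppose that $\psi^{d!}$ has order at least $N$ on $(\F_q[t]/P)^\times$, for some irreducible factor $P$ of $Q$. Then for all $m\geq1$,
\[
|\Sigma_d(m,\psi)|\leq(2Ne^d)^r\,(d-1)^m\,\big(N(2e)^dq^{1/2}\big)^{m/N}\,q^{m/2}.
\]
If $m<N$, then also
\[
|\Sigma_d(m,\psi)|\leq q^{m/2}\,[x^m]\prod_{j=1}^{d-1}(1-jx)^{1-r}.
\]
\end{theorem}

In particular, given $d$ and $\varepsilon>0$, we may choose first $N$ and then $q_0$ so that for all $q\geq q_0$ and all such $\psi$,
\begin{equation}\label{eq:lindelof}
|\Sigma_d(m,\psi)|\leq q^{\varepsilon r}\,q^{(1/2+\varepsilon)m}.
\end{equation}
We know of no earlier bound of this strength for $d\geq3$. Homological stability gives asymptotics for untwisted counts of extensions~\cite{EVW,LL}, with a saving limited by the stable range. For cubic fields over $\mathbb Q$, the error exponent in~\cite{BTT} is $2/3+\varepsilon$. Some condition on the order is to be expected, since characters of small order contribute to the secondary term of exponent $5/6$ in that case~\cite{TT}.

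Several ingredients are due to others. Cordes, Moore and Ramgoolam computed Euler characteristics of Hurwitz spaces in their work on Yang--Mills theory~\cite{CMR}, and the double ramification case is treated in~\cite{CGMSS}. The cancellation in Section~\ref{sec:arcs} is a geometric form of the Koszul property of the length-graded group algebra of $S_d$. That property appears in Visy's work on B\"odigheimer's slit model~\cite{Bod,Vis} and in the work of Bianchi~\cite{Bia1}. Theorem~\ref{thm:general}(a) for $X=\C$ and constant coefficients should be attributed to them. We take from Kapranov and Schechtman the idea of computing vanishing cycles on a real skeleton~\cite{KS}. Bounding a character sum through a range of cohomological degrees that shrinks as the order of the character grows is in the spirit of Sawin's work~\cite{Saw}. Our results do not determine the untwisted Betti numbers of $\cH$, nor the Hodge structure on the groups in Theorem~\ref{thm:milnor}.

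The paper is organised in the following way.
\begin{itemize}
\item Section~\ref{sec:hurwitz} defines the counts $M_k$ and describes the topology of Hurwitz spaces.
\item Section~\ref{sec:arcs} computes the cohomology of the space of covers branched along given arcs. This is where monotonicity appears.
\item Section~\ref{sec:milnor} proves parts (a) and (b) of Theorem~\ref{thm:general} and deduces Theorem~\ref{thm:milnor}.
\item Section~\ref{sec:twisted} proves part (c) and Theorem~\ref{thm:sums}.
\item Section~\ref{sec:applications} gives applications to double ramification loci, Betti numbers, and discriminants in arithmetic progressions.
\end{itemize}

\section{Monotone Hurwitz numbers and Hurwitz spaces}\label{sec:hurwitz}

\subsection{Monotone words}

The \emph{length} $|\tau|$ of $\tau\in S_d$ is $d$ minus its number of cycles. A \emph{word} is a sequence of transpositions $(a_1~b_1),\ldots,(a_j~b_j)$, written with $a_i<b_i$. It is \emph{monotone} if $b_1\leq\cdots\leq b_j$ and \emph{descending} if $b_1>\cdots>b_j$. It is \emph{reduced} if its product has length $j$. Its \emph{height} is the pair $(\sum b_i,\sum ib_i)$, and heights are ordered lexicographically. The first assertion below goes back to Jucys~\cite{Juc}.

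\begin{lemma}\label{lem:normal}
Each $\tau\in S_d$ is the product of a unique descending word. This word is reduced, and its letters generate a group whose orbits are the cycles of $\tau$. Every other reduced word with product $\tau$ has strictly greater height.
\end{lemma}

\begin{proof}
If $b$ is the largest point moved by $\tau$, then a descending word for $\tau$ must begin with $(\tau(b)~b)$. Existence and uniqueness follow by induction.

Regard the letters of a word as edges of a graph on $\{1,\ldots,d\}$. The word is reduced precisely when this graph is a forest, and then its components are the cycles of the product. A descending word gives a forest, because each vertex has at most one edge to a smaller vertex.

Take any reduced word for $\tau$, and root each tree at its least vertex. Each $b_i$ is at least as large as the endpoint of its edge that is farther from the root. These endpoints run once over the non-root vertices. So $\sum b_i$ is at least the sum of the non-root vertices, with equality precisely when the $b_i$ are those vertices in some order. Equality holds for the descending word. Among the orderings of distinct numbers, only the descending one minimises $\sum ib_i$. The last assertion now follows from uniqueness.
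\end{proof}

Let $\overline X$ be a compact Riemann surface of genus $h$, and let $X=\overline X\setminus\{\infty,s_1,\ldots,s_r\}$, with $r\geq0$. Fix $\sigma\in S_d$, conjugacy classes $\nu_1,\ldots,\nu_r$ of $S_d$, and an integer $m\geq1$.

\begin{definition}\label{def:M}
Let $M_k$ be the number of tuples consisting of permutations $\alpha_1,\beta_1,\ldots,\alpha_h,\beta_h$, permutations $\gamma_j\in\nu_j$, and monotone words $w_1,\ldots,w_k$ with $m$ letters in total, such that
\begin{itemize}
\item $[\alpha_1,\beta_1]\cdots[\alpha_h,\beta_h]\,\gamma_1\cdots\gamma_r\,w_1\cdots w_k=\sigma$, where each word stands for its product; and
\item the permutations and the letters of the words together generate a transitive subgroup of $S_d$.
\end{itemize}
\end{definition}

For $X=\C$ and $\sigma$ of cycle type $\mmu$, the number $M_1$ depends only on $\mmu$ and $m$~\cite{GGN}. There are $d!/\prod\mu_i$ permutations with labelled cycles of lengths $\mu_1,\ldots,\mu_n$. So in the normalisation of~\cite{DDM}, we have
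\begin{equation}\label{eq:M1}
M_1=\mu_1\cdots\mu_n\,\vec H_{g,n}(\mmu).
\end{equation}
For $X=\C^\times$, the numbers $M_1$ are, up to normalisation, the double monotone Hurwitz numbers that appear in the HCIZ integral.

\subsection{Hurwitz spaces}

A \emph{cover} is a holomorphic map $f\colon C\to\overline X$ of degree $d$ from a compact connected Riemann surface. A \emph{framing} is a labelling of the sheets over the germ of a fixed ray running into $\infty$. Framed covers have no non-trivial automorphisms. A branch point with monodromy $\tau$ is counted with multiplicity $|\tau|$.

\begin{definition}
The \emph{Hurwitz space} $\cH$ parametrises framed covers with monodromy $\sigma$ about $\infty$, monodromy in $\nu_j$ about $s_j$, and $m$ branch points in $X$, counted with multiplicity. We write $\br\colon\cH\to\Sym^mX$ for the branch morphism.
\end{definition}

For $X=\C$, a framing amounts to a labelling of the poles together with normalised tangent vectors, so we recover $\cH_{g,\mmu}$. A \emph{stratum} of $\Sym^mX$ is the set of divisors with a given list of multiplicities. We use two standard facts.
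\begin{enumerate}
\item[(H1)] The space $\cH$ is a smooth complex variety of pure dimension $m$, and $\br$ is a finite covering over each stratum.
\item[(H2)] Let $f\in\cH$, and let $\cD$ be a system of disjoint closed discs, one about each branch point. Let $U(f,\cD)$ consist of the covers that have as many branch points as $f$ inside each disc and that are isomorphic to $f$, as framed covers, outside the discs. These sets are open and form a basis of neighbourhoods of $f$.
\end{enumerate}
We recall the reasons. The covering property is the Riemann existence theorem. Deformations of $f$ are unobstructed, and the germ of $\cH$ at $f$ is a product with one factor for each ramification point over $X$. For a point of local degree $j$, the factor is the germ at $u^j$ of the space of polynomials $u^j+c_2u^{j-2}+\cdots+c_j$. For a cover in $U(f,\cD)$, the Riemann--Hurwitz formula forces the preimage of each disc to be a union of discs. So the cover arises from $f$ by replacing each $u^j$ with such a polynomial. The coefficients of this polynomial tend to zero precisely when its critical values do, which gives (H2). See~\cite[Chapter 5]{LZ}, and also~\cite{Bia2} for $X=\C$.

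\begin{lemma}\label{lem:lift}
Let $v\colon T\to\cH$ be continuous, and let $\eta\colon T\times[0,1]\to\Sym^mX$ be a homotopy starting at $\br\circ v$. Suppose that each path $\eta(t,\cdot)$ stays in one stratum. Then $\eta$ lifts uniquely to a homotopy starting at $v$.
\end{lemma}

\begin{proof}
By (H1), each path lifts uniquely. Call the resulting map $\tilde\eta$. Fix $(t_0,s_0)$ and discs $\cD$ for $f=\tilde\eta(t_0,s_0)$. On a neighbourhood $T'\times J$ of $(t_0,s_0)$, with $J$ an interval, the divisor $\eta(t,s)$ has the same number of points as $\br(f)$ inside each disc. The restriction of $\tilde\eta(t,s)$ to the outside of the discs is therefore independent of $s\in J$.

Suppose that $\tilde\eta(\cdot,s)$ is continuous at $t_0$ for one $s\in J$. After shrinking $T'$, we then have $\tilde\eta(T'\times J)\subset U(f,\cD)$. Each disc contains exactly one branch point of $\tilde\eta(t_0,s')$, for every $s'\in J$. Shrinking the discs about these points does not change the homotopy type of their complement. So (H2) and the continuity of $\eta$ show that $\tilde\eta$ is continuous at $(t_0,s')$. Starting from $s=0$ and covering $[0,1]$ by finitely many such intervals completes the proof.
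\end{proof}

Thus any continuous motion of branch points that neither merges nor splits them acts on covers. We use this without further comment.

Since $\cH$ is an oriented manifold of real dimension $2m$, Poincar\'e--Alexander duality gives
\begin{equation}\label{eq:duality}
H_i(\cH,\cH\setminus Z;L)\cong H_c^{2m-i}(Z;L)
\end{equation}
for each closed subset $Z$ and each local system $L$. The right hand side is sheaf cohomology with compact supports.

\section{Covers branched along arcs}\label{sec:arcs}

Let $A_1,\ldots,A_k$ be smooth open arcs in $X$ with disjoint tubular neighbourhoods. Let $E$ be an effective divisor supported outside these neighbourhoods. Fix integers $m_j\geq0$ with $m'=\sum m_j=m-\deg E$, and put
\[
Z=\br^{-1}\{E+D_1+\cdots+D_k : D_j\in\Sym^{m_j}A_j\}.
\]

We first describe the points of $Z$ by monodromy. Given $f\in Z$, choose compact subarcs $K_j\subset A_j$ containing its branch points on $A_j$. The \emph{external datum} $\rho$ of $f$ is its restriction, as a framed cover, to the complement of $E$ and the $K_j$. Enlarging the $K_j$ does not change the homotopy type of this complement, so $\rho$ ranges over a finite set that is independent of $f$.

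Fix a homotopy class of paths from the framing to one side of each arc. The branch points on $A_j$, read in order, then have monodromies $\tau_1,\ldots,\tau_s$. These are non-trivial, their lengths sum to $m_j$, and their product is the monodromy of $\rho$ about $K_j$. By van Kampen's theorem, $f$ is determined by $\rho$, these tuples and the positions of the branch points. All choices occur, subject to the conditions at the punctures and at $E$, and to transitivity.

Now replace each $\tau_i$ by its descending word and concatenate, to obtain a word $w_j$ with $m_j$ letters. We call $\lambda=(\rho;w_1,\ldots,w_k)$ the \emph{label} of $f$. By Lemma~\ref{lem:normal}, transitivity depends only on the label. A label is \emph{monotone} if each $w_j$ is monotone.

\begin{proposition}\label{pro:arcs}
For every local system $L$ on $Z$, we have $H_c^i(Z;L)=0$ for $i\neq m'$. The group $H_c^{m'}(Z;L)$ has a filtration whose quotients are stalks of $L$, one for each monotone label.
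\end{proposition}

\begin{proof}
By (H2), a limit in $Z$ of covers with fixed $\rho$ and fixed tuples is obtained by merging groups of consecutive branch points. The monodromies in a group are replaced by their product, and their lengths must add. Conversely, whenever the lengths add, the covers converge to the merged cover as the points collide.

Let $Z_\lambda$ be the set of covers with label $\lambda$, and identify each arc with $\R$. A point of $Z_\lambda$ is given by cutting each $w_j$ into descending blocks and placing the blocks in order along $A_j$. A descending word is reduced, and it is the descending word of its own product. So by the previous paragraph, $\br$ maps $Z_\lambda$ homeomorphically onto the product over $j$ of the sets
\[
\{x_1\leq x_2\leq\cdots\leq x_{m_j} : x_i<x_{i+1}\text{ whenever }b_i\leq b_{i+1}\}.
\]
Here, the $b_i$ are the larger entries of the letters of $w_j$. Hence
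\[
Z_\lambda\cong\R^{m'-c}\times[0,\infty)^c,
\]
where $c$ is the total number of positions with $b_i>b_{i+1}$. This space is contractible, so $L$ is constant on it. If $c>0$, its compactly supported cohomology vanishes. If $c=0$, which means that $\lambda$ is monotone, the cohomology is a stalk of $L$ in degree $m'$.

Define the height of a label to be the sum of the heights of its words. Merging branch points replaces some reduced subwords by the descending words with the same products. By Lemma~\ref{lem:normal}, this either preserves the label or strictly lowers its height. So the covers whose labels have height at most a given value form a closed set. The successive differences of these closed sets are topological disjoint unions of pieces $Z_\lambda$. The long exact sequences in compactly supported cohomology give the result.
\end{proof}

Suppose that $\Gamma$ is a disjoint union of $k$ properly embedded smooth arcs in $X$, and write $\cH_\Gamma=\br^{-1}(\Sym^m\Gamma)$. This is closed in $\cH$, and it is the disjoint union over $(m_1,\ldots,m_k)$ of spaces as above with $E=0$. Choose the paths as part of a standard system of generators for the fundamental group. The monotone labels are then exactly the tuples of Definition~\ref{def:M}, which gives the following.

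\begin{corollary}\label{cor:arcs}
The cohomology $H_c^*(\cH_\Gamma;L)$ is concentrated in degree $m$, where it has a filtration with $M_k$ quotients, each a stalk of $L$.
\end{corollary}

\section{Milnor fibres of Hurwitz spaces}\label{sec:milnor}

\subsection{Vanishing above the middle degree}

\begin{proof}[Proof of Theorem~\ref{thm:general}(a)]
By equation~\eqref{eq:duality}, we must show that $H_c^i(\cH;L)=0$ for $i<m$. Cut $X$ along a system $\Gamma$ of arcs between punctures so that the complement $V$ is an open disc. Identify $V$ with $\R^2$ so that the vertical lines are properly embedded in $X$. If $\Gamma$ is non-empty, this is done by letting them run between two vertices of the polygon $V$.

Filter $\cH$ first by the number of branch points in $V$, and then by the number $s$ of vertical lines that they occupy. Each successive difference is a disjoint union of pieces on which the number of branch points on each line, and on each arc of $\Gamma$, is constant. Moving the lines horizontally identifies such a piece with $\R^s\times Z$, where $Z$ is as in Proposition~\ref{pro:arcs} with $E=0$. So its compactly supported cohomology lies in degree $m+s\geq m$.
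\end{proof}

\subsection{Vanishing homology}

We use a simple observation. Let $Y_0\subset Y_1$ be open subsets of a manifold, both preserved by a continuous semiflow on $Y_1$. Suppose that every orbit in $Y_1$ eventually enters $Y_0$. Then the inclusion is a homotopy equivalence. Indeed, a partition of unity provides a continuous choice of a time by which each point has entered $Y_0$.

\begin{proof}[Proof of Theorem~\ref{thm:general}(b)]
Choose $R>0$ so that the half-plane $\{\re\geq R-1\}$ contains no critical value of $\varphi$ and no value of $\varphi$ at a puncture. Its preimage in $X$ consists of $\delta$ half-planes, each mapped isomorphically by $\varphi$.

Their boundaries are $\delta$ disjoint arcs between punctures. Extend these to a system of arcs that cuts $X$ into open discs. In the dual graph, choose a spanning forest rooted at the $\delta$ half-planes, and delete the arcs dual to its edges. We are left with a system $\Gamma$ whose complement consists of $\delta$ open discs. Each disc contains exactly one component of $\{\re\varphi\geq R\}$. Counting cells shows that $\Gamma$ has $k=\delta-\chi(X)$ arcs.

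The morphism $W$ is a locally trivial fibration outside a finite subset of $\C$~\cite{Ver}. Choose $T>mR$ so that $\{\re>T\}$ avoids this subset. Take $F=W^{-1}(T+1)$, and consider the inclusions
\[
F\ \subset\ Y_0=\{\re W>T\}\ \subset\ Y_1=\{\re\varphi(z_i)>R\text{ for some }i\}\ \subset\ Y_2=\cH\setminus\cH_\Gamma.
\]
We claim that all three are homotopy equivalences. For the first, this holds because $\{\re>T\}$ is contractible.

For the second, write $\varphi-R=x+\mathrm iy$ on each component of $\{\re\varphi\geq R\}$. Apply the flow $x+\mathrm iy\mapsto e^tx+\mathrm iy$ there, and the identity on the rest of $X$. Along the induced flow on $Y_1$, the function $\re W$ increases to $+\infty$. So the observation above applies.

For the third, identify each component of $X\setminus\Gamma$ diffeomorphically with $\R^2$, so that the set $\{\re\varphi>R\}$ becomes $\{x>0\}$. Take a vector field that is a positive multiple of $\partial/\partial x$ on each component. Choose it so small that its norm, in a complete metric on $X$, is at most $1$ and at most the distance to $\Gamma$. Its flow is complete and extends by the identity on $\Gamma$ to a continuous flow on $X$. This flow preserves $\{x>0\}$ in forward time, and every point outside $\Gamma$ eventually enters that set. The observation applies again, which proves the claim.

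Equation~\eqref{eq:duality} now gives
\[
H_i(\cH,F;L)\cong H_i(\cH,\cH\setminus\cH_\Gamma;L)\cong H_c^{2m-i}(\cH_\Gamma;L),
\]
and Corollary~\ref{cor:arcs} computes the right hand side. Finally, $\cH_\Gamma$ is closed and is a finite union of submanifolds of real codimension at least $m$. By general position, the pair $(\cH,\cH\setminus\cH_\Gamma)$ is $(m-1)$-connected.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:milnor}}

If $m=0$, then $\cH_{g,\mmu}$ is a point and $F_{g,\mmu}$ is empty, so there is nothing to prove. Otherwise, take $X=\C$ and $\varphi(z)=z^2$, so that $\delta-\chi(X)=1$. Rescaling $f$ identifies $F=F_{g,\mmu}$ with every fibre of $W$ over a positive real number. The assertion about homology follows from Theorem~\ref{thm:general}(b) and equation~\eqref{eq:M1}.

Now suppose that $|\mmu|\geq2g+n$ and $m\geq3$. The forgetful map $\cH\to\vec{\mathcal M}_{g,n}$ is a homotopy equivalence whenever $|\mmu|\geq2g+n-1$, by the Riemann--Roch theorem~\cite{Bia2}. Here, $\vec{\mathcal M}_{0,1}$ is taken to be a point. So $\cH$ is a classifying space for the mapping class group $\pi$ of a genus $g$ surface with $n$ boundary circles. By Harer's theorem~\cite{Har}, the cohomological dimension of $\pi$ is at most $\max(0,4g+2n-3)$, which is at most $m-1$.

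Since $(\cH,F)$ is $(m-1)$-connected and $m\geq3$, we have $\pi_1(F)=\pi$. The obstructions to deforming the identity map of $\cH$ into $F$ lie in cohomology groups of $\cH$ of degree at least $m$, which vanish. So there is a map $\cH\to F$ inducing an isomorphism on fundamental groups.

Apply Theorem~\ref{thm:general}(b) with $L=\Z[\pi]$. The filtration is by $\Z[\pi]$-submodules, and its quotients are free of rank one. The universal cover of $\cH$ is contractible. Hence the reduced homology of the universal cover of $F$ lies in degree $m-1$, where it is a free $\Z[\pi]$-module of rank $M_1$. By the Hurewicz theorem, a basis is represented by maps $S^{m-1}\to F$. The resulting map $\cH\vee\bigvee S^{m-1}\to F$ is an isomorphism on fundamental groups and on the homology of universal covers. It is therefore a homotopy equivalence. \qed

\begin{example}
For $(g,n)=(0,1)$, the Hurwitz space consists of the polynomials $u^d+c_2u^{d-2}+\cdots+c_d$. The function $W$ has degree $2d$ when $c_j$ has weight $j$, and its only critical point is $u^d$. The formula of Milnor and Orlik~\cite{MO} gives the Milnor number
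\[
\prod_{j=2}^d\frac{2d-j}{j}=\frac1d\binom{2d-2}{d-1},
\]
which agrees with the value of $d\,\vec H_{0,1}(d)$ in~\cite{DDM}. Singularities with Catalan Milnor numbers were considered by Chapoton~\cite{Cha}.
\end{example}

\begin{example}
For $g=1$ and $\mmu=(2)$, the Hurwitz space is the space of three distinct unordered points in $\C$, which has Euler characteristic $0$. The quadric $z_1^2+z_2^2+z_3^2=1$ has Euler characteristic $2$. The diagonals meet it in three copies of $\C^\times$ that share two points, and their union has Euler characteristic $-4$. So $\chi(F)=(2+4)/3!=1$ and $\chi(\cH,F)=-1$. This agrees with a single class in degree $3$, corresponding to the word $(1~2),(1~2),(1~2)$.
\end{example}

\section{Twisted cohomology and character sums}\label{sec:twisted}

\subsection{Generic vanishing}

\begin{proof}[Proof of Theorem~\ref{thm:general}(c)]
Write $L=\Lambda^{(m)}$. Vanishing for $i<m$ was shown in the proof of part (a). Cut $X$ along $k=-\chi(X)$ arcs between the other punctures, so that the complement of their union $\Gamma$ is a punctured disc about the given puncture. Identify this punctured disc with $S^1\times\R$.

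Filter $\cH$ first by the number of branch points in $S^1\times\R$, and then by the number $s$ of circles $S^1\times\{y\}$ that they occupy. Each successive difference is a disjoint union of pieces of the form
\begin{equation}\label{eq:pieces}
\R^s\times Y(m_1,\ldots,m_k;\,l_1,\ldots,l_s).
\end{equation}
Here, $Y$ is the space of covers with $m_j\geq0$ branch points on the $j$th arc of $\Gamma$ and $l_j\geq1$ branch points on the $j$th of $s$ fixed circles.

Rotating the points on the $j$th circle defines a flow on $Y$. A full turn is realised by an isotopy of $X$ supported in a thin annulus about that circle. This isotopy ends at the product of two opposite Dehn twists along curves that avoid the branch points. The monodromy of a cover along either curve has order dividing $d!$, so $d!$ full turns act trivially on $Y$. The monodromy of $L$ along the resulting closed orbits is $\zeta^{\pm l_jd!}$.

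The flow and parallel transport give a proper homotopy, through automorphisms of the pair $(Y,L)$, from the identity to multiplication by this scalar. Hence the scalar acts as the identity on $H_c^*(Y;L)$. It follows that $H_c^*(Y;L)=0$ unless every $l_j$ is a multiple of $N$.

So only pieces with $s\leq m/N$ contribute. Since $Y$ has real dimension at most $m$, their compactly supported cohomology lies in degrees at most $m+m/N$. If $N>m$, only $s=0$ contributes. In that case $H_c^*(\cH;L)=H_c^*(\cH_\Gamma;L)$, and Corollary~\ref{cor:arcs} applies.
\end{proof}

The same decomposition bounds the dimensions. Let $X$ be the complement of $r\geq2$ points in $\C$, let all the classes $\nu_j$ be trivial, and let $d\geq2$. Write $\cH^{\mathrm{all}}$ for the disjoint union of the Hurwitz spaces over all $\sigma\in S_d$.

\begin{lemma}\label{lem:betti}
Suppose that $\zeta^{d!}$ has order at least $N$, where $N$ is a positive integer. Then for every real $T\geq1$,
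\[
\sum_i\dim H_c^i(\cH^{\mathrm{all}};\Lambda^{(m)})\,T^i\leq(2Ne^d)^r\,(d-1)^m\,\big(N(2e)^dT\big)^{m/N}\,T^m.
\]
If $m<N$, the left hand side is at most $T^m\,[x^m]\prod_{j=1}^{d-1}(1-jx)^{1-r}$.
\end{lemma}

\begin{proof}
Here $k=r-1$. Monotone words and permutations, counted by length, have the respective generating functions
\[
\prod_{j=1}^{d-1}(1-jx)^{-1}\qquad\text{and}\qquad\prod_{j=1}^{d-1}(1+jx).
\]
The second assertion follows from the first of these and Theorem~\ref{thm:general}(c).

The number of monotone words with $l$ letters is at most
\[
(d-1)^l\prod_{j=1}^{d-2}\Big(1-\frac{j}{d-1}\Big)^{-1}=(d-1)^l\,\frac{(d-1)^{d-1}}{(d-1)!}\leq e^{d-1}(d-1)^l.
\]
Therefore, the number of pairs consisting of a permutation and a monotone word, with total length $l$, is at most
\[
e^{d-1}(d-1)^l\prod_{j=1}^{d-1}\Big(1+\frac j{d-1}\Big)\leq(2e)^{d-1}(d-1)^l.
\]

Consider a piece of the form~\eqref{eq:pieces}. Mark one point on each circle, and filter $Y$ by the multiplicities of the branch divisor at the marked points. Proposition~\ref{pro:arcs} applies to each part, with $E$ supported on the marked points. A monotone label is determined by a monotone word for each arc of $\Gamma$, and by a permutation and a monotone word for each circle. So the piece has compactly supported cohomology in degrees at most $m+s$, of total dimension at most
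\[
e^{(d-1)(r-1)}\,(2e)^{(d-1)s}\,(d-1)^m.
\]

There are $\binom{m+r-2}{s+r-2}$ choices of $(m_1,\ldots,m_{r-1};l_1,\ldots,l_s)$, and only $s\leq m/N$ contributes. The binomial theorem gives
\[
\sum_{0\leq s\leq m/N}\binom{m+r-2}{s+r-2}\leq N^{m/N+r-2}\Big(1+\frac1N\Big)^{m+r-2}\leq(2N)^{r-2}(eN)^{m/N}.
\]
Combining these bounds proves the first assertion.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sums}}

We transfer Lemma~\ref{lem:betti} to characteristic $p$ by the specialisation argument of~\cite[Section 7]{EVW}, applied one stratum at a time. Fix a prime $\ell\neq p$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\C$.

Let $B$ be the scheme of monic polynomials of degree $m$ that are prime to $Q$. Consider the stack of degree $d$ maps from smooth proper geometrically connected curves to $\mathbb P^1$ whose branch divisor has affine part in $B$. Since $p>d$, these covers are separable and tame, and the stack is Deligne--Mumford and quasi-finite over $B$. Let $\mathcal K=\br_!\overline{\mathbb Q}_\ell$. Its stalk at a geometric point is the space of functions on the finite set of isomorphism classes of covers with that discriminant. Thus $\mathcal K$ is pointwise pure of weight $0$, and its trace of Frobenius at $D\in B(\F_q)$ is
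\[
\sum_{D_K=D}\frac1{\#\operatorname{Aut}K}.
\]

Let $\mathcal L$ be the rank one sheaf on $B$ with trace function $\psi$, obtained from the Lang torsor of the torus of units modulo $Q$. The trace formula and Deligne's theorem on weights~\cite{Del} give
\begin{equation}\label{eq:deligne}
|\Sigma_d(m,\psi)|\leq\sum_i\dim H_c^i(B_{\overline\F_q};\mathcal K\otimes\mathcal L)\,q^{i/2}.
\end{equation}
Over $\overline\F_q$, the sheaf $\mathcal L$ is a tensor product of Kummer sheaves in the functions $D\mapsto D(a)$, one for each root $a$ of $Q$. For a root of $P$, the order of the Kummer sheaf is the order of $\psi$ on $(\F_q[t]/P)^\times$.

Lift the roots of $Q$ to the ring $\mathcal O$ of Witt vectors of $\overline\F_q$. The scheme $B$, the stack of covers and the two sheaves are then defined over $\mathcal O$. Stratify $B$ by the multiplicities of the roots of $D$. Up to a universal homeomorphism, each stratum is the quotient of an ordered configuration space by a free action of a finite group. This is a configuration space of points on $\mathbb P^1_{\mathcal O}$ with $r+1$ disjoint sections removed. It has a smooth proper compactification over $\mathcal O$ with relative normal crossings boundary, namely a fibre of a forgetful map between moduli spaces of stable rational curves.

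The sheaf $\mathcal K\otimes\mathcal L$ is lisse on this configuration space, since tame covers deform uniquely with their branch points~\cite[Expos\'e XIII]{SGA1}. It is tamely ramified along the boundary, by Abhyankar's lemma, since the generic characteristic is $0$. Hence its compactly supported cohomology on each stratum commutes with specialisation. By the long exact sequences of the stratification, the same holds on $B$.

We may therefore compute the dimensions in equation~\eqref{eq:deligne} over $\C$. There, the stack of covers is the quotient of $\cH^{\mathrm{all}}$ by $S_d$, which acts by changing the framing. The sheaf $\mathcal L$ becomes $\Lambda^{(m)}$, for a local system $\Lambda$ whose monodromy $\zeta$ about a lifted root of $P$ is such that $\zeta^{d!}$ has order at least $N$. So the cohomology in equation~\eqref{eq:deligne} has the dimension of the $S_d$-invariant part of $H_c^i(\cH^{\mathrm{all}};\Lambda^{(m)})$. Lemma~\ref{lem:betti} with $T=q^{1/2}$ gives both bounds. \qed

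\section{Applications}\label{sec:applications}

\subsection{Double ramification loci}

Let $\mathbf a=(a_1,\ldots,a_n)$ be non-zero integers with sum zero, and suppose that $2g-2+n>0$. The double ramification locus $\mathrm{DR}_g(\mathbf a)\subset\mathcal M_{g,n}$ consists of the pointed smooth curves on which $\sum a_ip_i$ is a principal divisor. It has complex dimension $2g-3+n$.

\begin{corollary}
We have $H_i(\mathrm{DR}_g(\mathbf a);\mathbb Q)=0$ for $i>2g-3+n$.
\end{corollary}

\begin{proof}
The choice of a function with divisor $\sum a_ip_i$ defines a $\C^\times$-bundle $Y\to\mathrm{DR}_g(\mathbf a)$ of orbifolds. Adding a framing at $\infty$ gives a finite cover of $Y$. This cover is also a finite cover of a Hurwitz space with $X=\C^\times$ and $m=2g-2+n$. Theorem~\ref{thm:general}(a) allows local coefficients, so $H_i(Y;\mathbb Q)=0$ for $i>m$. By the Gysin sequence, the top non-zero rational homology of $Y$ lies one degree above that of $\mathrm{DR}_g(\mathbf a)$.
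\end{proof}

\subsection{Betti numbers}

\begin{corollary}
If $X$ has at least two punctures, then $\dim H_m(\cH;\mathbb Q)\geq M_{-\chi(X)}$. In particular, the middle Betti number of a Hurwitz space over the thrice-punctured sphere, unramified over one of the two unframed punctures, is at least the corresponding count of double monotone factorisations.
\end{corollary}

\begin{proof}
Let $\Lambda_\zeta$ be a family of local systems with monodromy $\zeta$ and $\zeta^{-1}$ about two punctures, and with $\Lambda_1$ trivial. The homology of $\cH$ with coefficients in $\Lambda_\zeta^{(m)}$ is computed by specialising a finite complex of free $\C[\zeta^{\pm1}]$-modules. So its dimension in degree $m$ is upper semicontinuous in $\zeta$. When $\zeta$ is not a root of unity, this dimension is $M_{-\chi(X)}$, by Theorem~\ref{thm:general}(c) and equation~\eqref{eq:duality}.
\end{proof}

\subsection{Discriminants in arithmetic progressions}

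Fix $d$ and $\varepsilon>0$, and take $N$ and $q\geq q_0$ as in equation~\eqref{eq:lindelof}. Let $Q$ be irreducible of degree $r\geq2$. For a unit $a$ modulo $Q$, let $n(m,a)$ count the extensions $K$ with $\deg D_K=m$ and $D_K\equiv a\pmod Q$, each with weight $1/\#\operatorname{Aut}K$.

\begin{corollary}
If $a/a'$ is an $(N!\,d!)$-th power modulo $Q$, then
\[
|n(m,a)-n(m,a')|\leq2\,q^{\varepsilon r}\,q^{(1/2+\varepsilon)m}.
\]
\end{corollary}

\begin{proof}
By orthogonality, the difference is the average over all $\psi$ of $\big(\overline{\psi(a)}-\overline{\psi(a')}\big)\Sigma_d(m,\psi)$. If $\psi^{d!}$ has order less than $N$, then $\psi(a)=\psi(a')$. Equation~\eqref{eq:lindelof} applies to every other character.
\end{proof}

The expected size of $n(m,a)$ is of order $q^{m-r}$. The bound is smaller than this for $r$ up to nearly $m/2$, and the index of the subgroup of $(N!\,d!)$-th powers is bounded in terms of $d$ and $\varepsilon$ alone.

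\end{document}
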